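\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\calI{\mathcal I}
\def\calJ{\mathcal J}
\def\calN{\mathcal N}
\def\calT{\mathcal T}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\def\e{\mathbf e}
\def\la{\langle}
\def\ra{\rangle}
\def\pt{\partial}
\def\ve{\varepsilon}
\def\vphi{\varphi}
\def\hphi{\widehat\varphi}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Vol{\operatorname{Vol}}
\def\Ind{\operatorname{Ind}}

\begin{document}
\title{Stokes constants of state-integrals and the 3D-index}
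\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis, Gu and Mari\~no conjectured that the Stokes constants which
relate the geometric perturbative series of a hyperbolic knot to itself are the
coefficients of the 3D-index. This was known for the $4_1$ and $5_2$ knots, whose
state-integrals are one-dimensional. We prove it in any dimension, for geometric
triangulations that satisfy a stable form of volume rigidity. We verify that
condition for all hyperbolic two-bridge links, all hyperbolic once-punctured
torus bundles, and all manifolds glued from regular ideal tetrahedra or from
regular ideal octahedra. The proof identifies the coefficients of the 3D-index
with intersection numbers of contours of the state-integral.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{State-integrals and their Stokes constants}

An ideal triangulation of a cusped hyperbolic 3-manifold gives rise to three
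quantum invariants: a holomorphic function (the state-integral \cite{AK}), a
formal power series \cite{DG,GSW}, and a $q$-series with integer coefficients
(the 3D-index \cite{DGG,GHRS}). Garoufalidis and Kashaev \cite{GK} factorized the
state-integrals of the $4_1$ and $5_2$ knots into $q$-series. They reported
experiments, later published in \cite{GZ}, which tie these $q$-series to both of
the other invariants. Garoufalidis, Gu and Mari\~no \cite{GGM} then conjectured a
direct relation: the Borel transform of the formal series has singularities along
the imaginary axis, and their Stokes constants are the coefficients of the
3D-index. For $4_1$ and $5_2$, the conjectures of \cite{GGM} were proved by
Fantini and Wheeler \cite{FW}, using the one-dimensional integrals of \cite{GK}.
Here we treat integrals of any dimension.

We begin with the definitions. Let $M$ be an oriented cusped hyperbolic
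3-manifold of finite volume, with a slope chosen on each cusp. For a link
complement we choose the meridians. Let $\calT$ be a \emph{geometric} ideal
triangulation of $M$: the shapes $z^0_1,\dots,z^0_N$ of the complete structure lie
in the upper half-plane. Write $z'=1/(1-z)$ and $z''=1-1/z$, and let $Z,Z''$ be
logarithms of $z,z''$. The logarithmic gluing equations of the edges and of the
chosen slopes are equivalent to $N$ equations
\begin{equation}
\label{eq.NZ}
\bA Z+\bB Z''=\pi i\nu
\end{equation}
with integer $\bA,\bB,\nu$ and with $\bA\bB^t$ symmetric \cite{NZ}. There are
integer vectors $f,f''$ with $\bA f+\bB f''=\nu$ \cite{Ne}. After a cyclic
relabeling of the shapes we may assume that $\bB$ is invertible
\cite[App.A]{DG}. Put $\mathbf 1=(1,\dots,1)$ and
$$
Q=\bB^{-1}\bA=Q^t,\qquad r=\tfrac12(\bB^{-1}\nu-Q\mathbf 1),\qquad
\Lambda=\{m\in\BZ^N \mid Qm\in\BZ^N\}.
$$
The existence of $f,f''$ shows that $2r\cdot m\in\BZ$ for $m\in\Lambda$.

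The tetrahedron index $I_\Delta$ and the \emph{3D-index} are defined by
\begin{gather}
\label{eq.ID}
\sum_{e\in\BZ}I_\Delta(m,e)x^e=
\frac{(q^{1-m/2}x^{-1};q)_\infty}{(q^{-m/2}x;q)_\infty},\\
\label{eq.Ind}
\Ind(q)=\sum_{m\in\Lambda}(-q^{1/2})^{-m\cdot\bB^{-1}\nu}
\prod_{j=1}^N I_\Delta\bigl(m_j,-(Qm)_j\bigr)
=1+\sum_{k\in\frac12\BZ,\ k>0}I_k\,q^k .
\end{gather}
For a knot in $S^3$ we have $\Lambda=\bB^t\BZ^N$, and \eqref{eq.Ind} is the rotated
index at $(0,0)$, which is the version used in \cite{GGM,GZ}.

Let $\e(x)=e^{2\pi ix}$, let $\Pi=\BC\setminus\{x\in\BR\mid |x|\ge\frac12\}$, and
define on $\Pi$ and $\Pi^N$
$$
L(w)=\frac{1}{2\pi i}\mathrm{Li}_2(-\e(w)),\qquad
S(w)=\sum_jL(w_j)+2\pi i\bigl(\tfrac12w\cdot Qw+r\cdot w\bigr),
$$
where $L$ is continued from the principal branch at $w=0$. By \eqref{eq.NZ}, the
point $w^0_j=\frac12-\frac1{2\pi i}\log z^0_j$ is critical for $S$. Put
$a=\Re w^0\in(0,\frac12)^N$. For $\tau=b^2\in\BC\setminus(-\infty,0]$, the
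\emph{state-integral} is
$$
\calI(\tau)=\int_{(1+\tau)a+ib\BR^N}
\e\Bigl(\frac{\frac12w\cdot Qw+(1+\tau)\,r\cdot w}{\tau}\Bigr)
\prod_{j=1}^N\Phi_b(iw_j/b)\,dw ,
$$
where $\Phi_b$ is Faddeev's quantum dilogarithm, normalized as in \cite{AK,GK}.
On $a+i\BR^N$ the Hessian of $\Re S$ is diagonal and negative definite. As in
\cite{AK,BW}, the saddle point method therefore gives, for $\tau\to0^+$,
\begin{equation}
\label{eq.phi}
\calI(\tau)=c\,\tau^{N/2}\e(N\tau/48)\,e^{S(w^0)/\tau}\calJ(\tau),\qquad
\calJ(\tau)\sim\vphi(\tau)=\sum_{n\ge0}\vphi_n\tau^n,
\end{equation}
with $c\ne0$ and $\vphi_0=1$. Up to a constant and the exponential of a multiple of
$\tau$, the series $\vphi$ is the perturbative invariant of \cite{DG,GSW} at
$\hbar=2\pi i\tau$. Such factors do not affect Stokes constants. The Borel
transform of $\vphi$ is
$$
\hphi(\zeta)=\sum_{n\ge0}\vphi_n\frac{\zeta^n}{n!}.
$$

Let $D$ be the Bloch--Wigner function. \emph{Volume rigidity} \cite{Fr,FK} says
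that a solution $z\in(\BC\setminus\{0,1\})^N$ of the multiplicative edge equations
satisfies $\sum_jD(z_j)\le\Vol(M)$, with equality only when its holonomy is the
geometric one, that is, only for $z=z^0$. We need the same for approximate
solutions.

\begin{definition}
The triangulation $\calT$ is \emph{sharp} if the following holds. Take any sequence
of points $(Z,Z'')\in\BC^{2N}$ with $e^{-Z_j}+e^{Z''_j}=1$, and put $z_j=e^{Z_j}$. If
$$
\bA Z+\bB Z''\to\pi i\nu\qquad\text{and}\qquad
\liminf\sum_jD(z_j)\ge\Vol(M),
$$
then $z\to z^0$.
\end{definition}

\begin{theorem}
\label{thm.1}
Let $\calT$ be a sharp geometric triangulation.

{\rm(a)} The series $\hphi$ converges near $0$. For some $\delta>0$ it continues
analytically along every path in $\{\Re\zeta>-\delta\}\setminus\pi i\BZ$. In
particular it is holomorphic for $\Re\zeta>0$.

{\rm(b)} For every positive $k\in\frac12\BZ$, this holomorphic function satisfies
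\begin{equation}
\label{eq.main}
\hphi(\pm2\pi ik+\xi)=\pm\frac{I_k}{2\pi i}\,\hphi(\xi)\log\xi
+(\text{a function holomorphic at }\xi=0),
\end{equation}
where $I_k$ is the coefficient of $q^k$ in the 3D-index.

{\rm(c)} The series $\vphi$ is Borel summable in every direction of the right
half-plane, and its sum is the normalized state-integral $\calJ$.
\end{theorem}

\begin{remark}
The geometric series of \cite{GGM} is the exponentially large one, which
corresponds to $\vphi(-\tau)$. Its Stokes constant at $2\pi ik$ is the coefficient
of $-\frac1{2\pi i}\hphi(-\xi)\log\xi$ in $\hphi(-2\pi ik-\xi)$. By \eqref{eq.main}
this is $I_k$, which is the conjecture of \cite{GGM}.
\end{remark}

\subsection{Sharp triangulations}

Let $v_3=1.0149\dots$ be the maximum of $D$.

\begin{theorem}
\label{thm.2}
The following geometric triangulations are sharp.

{\rm(a)} Those with $\Vol(M)>(N-1)v_3$, in particular all triangulations by regular
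ideal tetrahedra.

{\rm(b)} Those obtained from a decomposition into regular ideal octahedra by
cutting each octahedron into four tetrahedra around a diagonal.

{\rm(c)} The Sakuma--Weeks triangulation of any hyperbolic two-bridge link.

{\rm(d)} The monodromy triangulation of any hyperbolic once-punctured torus
bundle, with the boundary of the fiber as the chosen slope.
\end{theorem}

The manifolds in (b) are plentiful: every closed oriented 3-manifold is a Dehn
filling of one of them \cite{CT}. Part (a) applies to the $(-2,3,7)$-pretzel knot,
which has $N=3$ and volume $2.828\dots$.

\begin{corollary}
The conjecture of Garoufalidis--Gu--Mari\~no on the 3D-index holds for every
hyperbolic two-bridge knot and for the $(-2,3,7)$-pretzel knot. For all manifolds
in Theorem \ref{thm.2}, the perturbative series determines the 3D-index.
\end{corollary}

\begin{remark}
We do not prove the conjecture for all hyperbolic knots, and we do not expect
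every geometric triangulation to be sharp. Sharpness enters only through Lemma
\ref{lem.grad}. The description of the 3D-index by intersection numbers
(Proposition \ref{prop.int}) holds for every geometric triangulation.
\end{remark}

\subsection{The case of the $4_1$ knot, and earlier work}

For the $4_1$ knot, the 3D-index is the product of the two $q$-series of \cite{GK}
(see \cite{GZ}):
$$
\Ind(q)=g(q)G(q)=1-8q-9q^2+18q^3+46q^4+\dots .
$$
So Theorem \ref{thm.1} recovers the constants $-8,-9,18,\dots$ of \cite{GGM}. Our
proof uses neither a factorization of the state-integral nor a list of the
non-geometric critical points.

That Stokes constants of exponential integrals are intersection numbers of
thimbles is classical \cite{Ph,AGV}. Witten \cite{Wi} and Kontsevich--Soibelman
\cite{KS} advocated this point of view in complex Chern--Simons theory, and work on
thimbles of state-integrals in several variables has been announced by Andersen,
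Fantini, Kontsevich and Wheeler. The classical theory does not apply directly,
because $\Phi_b$ has a Stokes phenomenon of its own. In \cite{FW} this is handled
by an iterative algorithm in one variable. We instead write $\Phi_b$ as a product
of Gamma functions and replace many of them by Euler integrals. This is a
truncation of the Landau--Ginzburg model which physicists attach to a
three-dimensional theory on a circle \cite{AHKT,CGV}.

\section{Proofs}

\subsection{A product of Gamma functions}

Unless it indexes a power series, $n$ now denotes an element of $\BZ+\frac12$. Let
$\Gamma^*(s)=\Gamma(s+\frac12)e^ss^{-s}/\sqrt{2\pi}$. Its Stirling series
$$
\mathsf G(s)=\exp\sum_{k\ge1}\frac{B_{2k}(1/2)}{2k(2k-1)}\,s^{1-2k}
$$
satisfies $\mathsf G(-s)=1/\mathsf G(s)$. Shintani's product for the double Gamma
function \cite{Sh} gives
\begin{equation}
\label{eq.prod}
\Phi_b(iw/b)=\e(\tau/48)\,e^{L(w)/\tau}
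\prod_{n>0}\frac{\Gamma^*((n-w)/\tau)}{\Gamma^*((n+w)/\tau)} ;
\end{equation}
compare \cite{GK2}. This holds for $w\in\Pi$ and $\tau>0$, and it persists under
analytic continuation while the arguments of $\Gamma^*$ avoid the negative axis.
Hence $\vphi$ is the normalized formal Gaussian integral at $w^0$ of
$$
e^{S(w)/\tau}\,\e(r\cdot w)\prod_{j,n}\mathsf G((n-w_j)/\tau).
$$
Products and sums over $n$ are taken symmetrically.

Fix a large integer $\ell$, let $\calN=\{n\mid-\ell<n<\ell+1\}$, and choose branches
$u^0_n(w)$ of $\log(n-w)$ on $\Pi$. The function
$$
R(w)=L(w)-\sum_{n\in\calN}(n-w)(u^0_n(w)-1)
$$
extends holomorphically to $|w|<\ell$, because
$e^{R'(w)}=\prod_{n\in\calN}(n-w)/(1+\e(w))$ has neither zeros nor poles there.
The space
$$
X_\ell=\{w\in\BC^N\mid |w|\le\ell/2\}\times\BC^{N\times\calN}
$$
has even complex dimension $2d=N(2\ell+2)$. On it we define
\begin{align*}
s_j&=R(w_j)+\sum_{n\in\calN}\bigl((n-w_j)u_{jn}-e^{u_{jn}}\bigr),\\
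V(w,u)&=S(w^0)-2\pi i\bigl(\tfrac12w\cdot Qw+r\cdot w\bigr)-\sum_js_j,\\
\omega&=dw\prod_{j}\prod_{n\in\calN}e^{u_{jn}/2}du_{jn},\\
\Psi(w,\tau)&=\e(r\cdot w)\prod_j\prod_{n\notin\calN}\mathsf G((n-w_j)/\tau).
\end{align*}
The equations $\pt_uV=0$ read $e^{u_{jn}}=n-w_j$. On the branch $u^0$ the function
$V$ reduces to $V_0(w):=S(w^0)-S(w)$.

For $n\notin\calN$ we have $|n-w_j|>\ell/2$. Since
$|B_{2k}(1/2)|\le 2(2k)!/(2\pi)^{2k}$, the Borel transform of $\log\Psi$ converges in
the disc of radius $\pi\ell$. Exponentiation preserves this property. So the Borel
transform $\widehat\Psi(w,\xi)$ of $\Psi$ is holomorphic for $|w|\le\ell/2$ and
$|\xi|<\pi\ell$.

By Euler's integral, the formal Gaussian integral at a point $u_*$ with
$e^{u_*}=c$ is
\begin{equation}
\label{eq.euler}
\int e^{(cu-e^u)/\tau}e^{u/2}du\sim
\sqrt{2\pi\tau}\,e^{(cu_*-c)/\tau}\,\mathsf G(c/\tau),
\end{equation}
provided that $e^{u/2}du$ has the direction of $\sqrt\tau$ at $u_*$. Note that this
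orientation is reversed when $u_*$ is shifted by $2\pi i$.

\subsection{The geometric critical points and their contours}

Call a critical point of $V$ \emph{geometric, over $m$}, if $w=w^0+m$ with
$m\in\BZ^N$. Let $p_0=(w^0,u^0(w^0))$.

\begin{lemma}
\label{lem.crit}
Let $m\in\BZ^N$ and $w^*\in\Pi^N\cap(m+\Pi^N)$. Put $m^*_j=m_j$ if $\Im w^*_j<0$, and
$m_j^*=0$ otherwise. For $\kappa\in\BZ^{N\times\calN}$, let $u^\kappa$ be the branch
of $(\log(n-w_j))$ on $m+\Pi^N$ which equals $u^0+2\pi i\kappa$ near $w^*$. The
point $p=(w^0+m,u^\kappa(w^0+m))$ is critical if and only if
\begin{equation}
\label{eq.kappa}
\sum_n\kappa_{jn}=(Qm)_j-m^*_j\qquad(j=1,\dots,N).
\end{equation}
In that case $m\in\Lambda$, the point $p$ is nondegenerate,
$V(w,u^\kappa(w))=V_0(w-m)+V(p)$, and
\begin{equation}
\label{eq.Vp}
V(p)=-2\pi i\Bigl(r\cdot m+\sum_{j,n}\kappa_{jn}\bigl(n-\tfrac{m_j}2\bigr)\Bigr)
\in\pi i\BZ .
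\end{equation}
\end{lemma}

\begin{proof}
The function $L$ is periodic in the upper half-plane, and $L(w)+L(-w)+\pi iw^2$ is
constant. With $v=w-m/2$, it follows that $L(w_j)-L(w_j-m_j)=-2\pi im_j^*v_j$ near
$w^*$. Therefore
$$
\frac{V_0(w-m)-V(w,u^\kappa(w))}{2\pi i}
=\sum_jv_j\Bigl((Qm)_j-m^*_j-\sum_n\kappa_{jn}\Bigr)
+r\cdot m+\sum_{j,n}\kappa_{jn}\bigl(n-\tfrac{m_j}2\bigr).
$$
The lemma follows, since $w^0$ is a nondegenerate critical point of $V_0$ and the
Hessian of $V$ in $u$ is invertible.
\end{proof}

Let $G$ be the group of translations $u\mapsto u+2\pi i\kappa$ with
$\sum_n\kappa_{jn}=0$ for all $j$. It changes $V$ by constants in $2\pi i\BZ$, and it
acts transitively on the geometric points over a given $m$.

The critical values of $f_c(u)=e^u-cu$ differ by multiples of $2\pi ic$, and $f_c$
has no finite asymptotic value. So if $\Re(ce^{-i\psi})\ne0$, each critical point
$u_*$ lies on a curve $t\mapsto u(t)$, $t\in\BR$, with
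$f_c(u(t))=f_c(u_*)+e^{i\psi}t^2$. This is the \emph{thimble of direction $\psi$}.
It depends smoothly on $c$ and $\psi$. We orient it so that $e^{u/2}du$ has the
direction of $e^{i\psi/2}$ at $t=0$.

Let $p$ be geometric over $m$, and let $|\theta|<\pi$. Define a contour
$C^p_\theta$, parametrized by $(x,t)\in\BR^{2d}$, as follows. Put
$$
w=m+a+ie^{i\theta/2}x,
$$
and let $u_{jn}$ run over the thimble of $f_{n-w_j}$ of direction $\theta/2$ through
$u^\kappa_{jn}(w)$. These thimbles exist for all $x$, because
\begin{equation}
\label{eq.sign}
\Re\bigl((n-w_j)e^{-i\theta/2}\bigr)=(n-m_j-a_j)\cos(\theta/2)\ne0 .
\end{equation}
On $C^p_\theta$ we have $V=V(p)+V_0(w-m)+e^{i\theta/2}|t|^2$.

Let $\alpha_j,\alpha_j',\alpha_j''>0$ be the arguments of the three shapes of the
$j$-th tetrahedron in the complete structure. The imaginary part of
\eqref{eq.NZ} gives
\begin{equation}
\label{eq.angles}
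2\pi(Qa+r)_j=\alpha''_j,\qquad 2\pi a_j=\alpha'_j+\alpha''_j .
\end{equation}
Along $a_j+ie^{i\theta/2}\BR$, the function $L(w)$ is bounded for $x_j\ge0$, and
$L(w)+\pi iw^2$ is bounded for $x_j\le0$. Put $h_\theta=\Re(e^{-i\theta}V)$ and
$x_\pm=\max(\pm x,0)$. The terms quadratic in $x$ do not contribute to $h_\theta$,
and \eqref{eq.angles} gives
\begin{equation}
\label{eq.proper}
h_\theta=h_\theta(p)+\cos(\theta/2)
\Bigl(\sum_j(\alpha_j''x_{j,+}+\alpha_j'x_{j,-})+|t|^2\Bigr)+O(1)
\quad\text{on }C^p_\theta .
\end{equation}
The error is independent of $\ell$, and locally uniform in $\theta$. On $C^p_0$ the
function $\Re V$ is positive except at $p$, where it has a nondegenerate minimum.

Choose Morse coordinates at $p$, with $V-V(p)=\sum\eta_i^2$. For small $\xi$ let
$T^p(\xi)$ be $\sqrt\xi$ times the unit ball of $\BR^{2d}$. Near $p$, the contour
$C^p_0$ is a graph over $\BR^{2d}$ with $|\Im\eta|<|\Re\eta|$ away from $p$. We use
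this to orient $\BR^{2d}$. As $2d$ is even, the sign of $\sqrt\xi$ does not matter.

\begin{lemma}
\label{lem.local}
There is $c_\ell\neq0$ such that, for small $\xi$,
$$
F_p(\xi):=\int_{T^p(\xi)}\widehat\Psi\bigl(w,V(p)+\xi-V\bigr)\,\omega
=c_\ell\,\e(r\cdot m)\sum_{n\ge0}\vphi_n\frac{\xi^{n+d}}{(n+d)!}.
$$
\end{lemma}

\begin{proof}
The function $F_p$ is holomorphic at $0$. Its Taylor series is the Borel transform
of the formal Gaussian integral of $\Psi e^{-(V-V(p))/\tau}\omega$ at $p$. Integrate
over $u$ first. By \eqref{eq.euler} and Lemma \ref{lem.crit}, the result is
$(2\pi\tau)^{d-N/2}$ times
$$
e^{-V_0(w-m)/\tau}\,\e(r\cdot w)\prod_{j}\prod_{n\in\BZ+\frac12}
\mathsf G((n-w_j)/\tau).
$$
The product is periodic in $w$, so a translation by $m$ finishes the proof.
\end{proof}

\subsection{A gradient estimate}

Let $U\subset\BC^N$ be the union of the balls of a small fixed radius centered at
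$w^0+\BZ^N$. We take the radius so small that the coordinates of points of
$\overline U$ stay away from $\BZ+\frac12$, and that every critical point with
$w\in\overline U$ is geometric. The latter is possible, uniformly in $\ell$, by the
identity in the proof of Lemma \ref{lem.crit}: the coefficients of the $v_j$ lie in
a discrete set, and $w^0$ is an isolated critical point of $V_0$. We use the
Euclidean metric on $X_\ell$.

\begin{lemma}
\label{lem.grad}
Let $\calT$ be sharp.

(a) There are $\epsilon,\delta>0$, independent of $\ell$, such that
$(1+|w|)\,|\nabla V|\ge\epsilon$ whenever $\Re V\ge-\delta$ and $w\notin U$.

(b) For fixed $\ell$, a sequence in $X_\ell$ with $\Re V\ge-\delta$ and $\nabla V\to0$
has a subsequence which converges, modulo $G$, to a geometric critical point.
\end{lemma}

\begin{proof}
Put $y_j=-\pt s_j/\pt w_j=\sum_nu_{jn}-R'(w_j)$. Then
$$
\pt_wV=y-2\pi i(Qw+r),\qquad \pt V/\pt u_{jn}=e^{u_{jn}}-(n-w_j).
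$$

Consider first a point where $\pt_uV=0$. There $e^{y_j}=1+\e(w_j)$. So
$Z=\pi i\mathbf 1-2\pi iw$ and $Z''=y$ satisfy $e^{-Z_j}+e^{Z_j''}=1$ and
\begin{equation}
\label{eq.approx}
\bA Z+\bB Z''-\pi i\nu=\bB\,\pt_wV .
\end{equation}
If $u=u^0(w)+2\pi i\kappa$, then $s_j=L(w_j)+2\pi i\sum_n\kappa_{jn}(n-w_j)$. The
definition of $D$ then gives $\Re s_j=-D(z_j)/2\pi+\Im w_j\Im y_j$, with
$z_j=e^{Z_j}$. By continuity this also holds for $w_j\notin\Pi$. Hence
\begin{equation}
\label{eq.level}
\Re V=\frac1{2\pi}\Bigl(\sum_jD(z_j)-\Vol(M)\Bigr)-\Im w\cdot\Im\pt_wV .
\end{equation}

Suppose that (a) fails. Then there is a sequence of points, with varying $\ell$,
such that $w\notin U$, $\liminf\Re V\ge0$, and $\gamma=|\nabla V|$ satisfies
$(1+|w|)\gamma\to0$. In particular $y=O(1+|w|)$. We move these points to the locus
$\pt_uV=0$ in two steps. All constants are independent of $\ell$. Let $n_j\in\calN$
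be a half-integer nearest to $w_j$.

First, for $n\ne n_j$, replace $u_{jn}$ by the nearest value of $\log(n-w_j)$. It
changes by $O(|\pt V/\pt u_{jn}|/|n-w_j|)$. Since $\sum_{n\ne n_j}|n-w_j|^{-2}$ is
bounded, Cauchy--Schwarz shows that $y$ changes by $O(\gamma)$. Also $V$ changes by
$O(\gamma^2)$.

Keeping the equations $e^{u_{jn}}=n-w_j$ for $n\neq n_j$, we now have
$$
s_j=g_j(w_j)+(n_j-w_j)u_{jn_j}-e^{u_{jn_j}},\qquad
e^{g_j'(w)}=\frac{n_j-w}{1+\e(w)} .
$$
The function $g_j''$ is bounded in the strip $|\Re w-n_j|\le\frac34$. Second,
replace $w_j$ by $n_j-e^{u_{jn_j}}$. This changes $w$ and $y$ by $O(\gamma)$, and $V$
by $O((1+|w|)\gamma)$.

At the new points $\pt_uV=0$ and $\pt_wV=O(\gamma)$. By \eqref{eq.approx},
\eqref{eq.level} and sharpness, $z\to z^0$. So the distance from $w$ to
$w^0+\BZ^N$ tends to zero, a contradiction.

In (b), part (a) shows that eventually $w\in U$. Then $\pt_uV\to0$ bounds
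$\Re u_{jn}$, and $\pt_wV\to0$ bounds $\sum_n\Im u_{jn}$. Thus the sequence is
bounded modulo $G$, and its limit points are critical with $w\in\overline U$.
\end{proof}

\subsection{Contours and thimbles}

In this section $\calT$ is sharp. A \emph{bounded chain} is a family of compact
smooth chains in $X_\ell$, one for each large $\ell$, on which $|w|$ and $|V|$ are
bounded independently of $\ell$. For example, fix $m$ and $V(p)$. The
\emph{truncation} of $C^p_\theta$ to a ball of fixed radius in the parameters
$(x,t)$ is then a bounded chain.

Let $\Omega=\{\Re\zeta>-\delta\}\setminus\pi i\BZ$. Lift a bounded vector field
$\chi$ on $\Omega$ to the field $\chi(V)\overline{\nabla V}/|\nabla V|^2$. Choose a
smooth function $\rho(w)$ which is comparable to $1+|w|$, has bounded gradient, and
is constant on each ball of $U$. By Lemma \ref{lem.grad}(a), along the lifted flow
\begin{equation}
\label{eq.gronwall}
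|d\rho/dt|\le C|\chi|\rho ,
\end{equation}
with $C$ independent of $\ell$. By Lemma \ref{lem.grad}(b) and \eqref{eq.Vp}, for
fixed $\ell$ the speed is bounded while $V$ stays in a compact subset of $\Omega$.
So for large $\ell$ the flow exists over any given path in $\Omega$, and a bounded
chain sweeps out a bounded chain.

Let $\gamma$ be a path which starts at $V(p)$ and then stays in $\Omega$. Transport
the boundary of $T^p(\xi)$ along $\gamma$. This gives a bounded chain $T^p(\gamma)$
lying over $\gamma$, with boundary in the fiber over its endpoint. A homotopy of
$\gamma$ in $\Omega$ induces a homotopy of $T^p(\gamma)$. Write $T^p_\theta$ for the
thimble over the ray $V(p)+e^{i\theta/2}\BR_{\ge0}$. Its truncations are the
thimbles over initial segments.

\begin{proposition}
\label{prop.compare}
Fix $|\theta|<\pi$, a real number $H$, and the values of $m$ and $V(p)$. All
sufficiently long truncations satisfy
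$$
C^p_\theta-T^p_\theta=\pt W+E,
$$
where $W$ and $E$ are bounded chains and $h_\theta>H$ on $E$.
\end{proposition}

\begin{proof}
Because of the action of $G$, it is enough to treat one point $p$ for each $\ell$.
Contracting $\Im\eta$ in the Morse chart moves a neighborhood of $p$ in $C^p_0$ into
$\BR^{2d}$. Multiplying by $e^{is\theta/4}$, for $0\le s\le1$, then moves it into
$T^p_\theta$. Throughout, $\Re V>0$ away from $p$. Hence $C^p_0-T^p_\theta$ is a
boundary plus a chain in $\{\Re V>0\}$.

Next rotate $C^p_{\theta'}$ from $\theta'=0$ to $\theta'=\theta$. By
\eqref{eq.proper}, $h_{\theta'}$ is as large as we like on the boundary of a long
truncation. Now $h_{\theta'}$ is a combination of $\Re V$ and $h_\theta$ with bounded
nonnegative coefficients. So at each point swept out by this boundary, either
$\Re V>0$ or $h_\theta>H+3$.

We obtain $C^p_\theta-T^p_\theta=\pt W'+E'$ with bounded chains $W',E'$, where
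$$
E'\subset\{\Re V>0\}\cup\{h_\theta>H+3\},\qquad \pt E'\subset\{h_\theta>H+3\}.
$$
Apply to $E'$ the lift of the vector field $e^{i\theta/2}$, multiplied by a
nonnegative cutoff which is $1$ for $h_\theta\le H+1$ and $0$ for $h_\theta\ge H+2$.
The flow fixes $\pt E'$, and the points that move stay over the right half-plane.
After a time independent of $\ell$ it carries $E'$ into $\{h_\theta>H\}$.
\end{proof}

\subsection{An intersection computation}

Fix $\ve=\pm1$. Let $\la\,\cdot\,,\cdot\,\ra$ denote the intersection number of
half-dimensional chains in a space $\BC^s$, with its sign normalized by
$\la e^{i\ve\psi}\BR^s,\BR^s\ra=1$ for $0<\psi<\pi$. With this normalization it is
multiplicative in products.

Since $h_{\pm\pi/2}=\pm\Im V$, Equation \eqref{eq.proper} shows that
$C^{p_0}_{\ve\pi/2}$ and $C^p_{-\ve\pi/2}$ meet in a set of parameters which is
bounded in terms of $V(p)$ alone. Their intersection number is therefore defined,
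for large $\ell$, by any long truncations.

\begin{proposition}
\label{prop.int}
Let $\calT$ be any geometric triangulation. Fix $m\in\Lambda$ and
$k\in\frac12\BZ$. For large $\ell$, the sum
$$
\e(r\cdot m)\sum_{p}\bigl\la C^{p_0}_{\ve\pi/2},\,C^p_{-\ve\pi/2}\bigr\ra ,
$$
over the geometric points $p$ over $m$ with $V(p)=2\pi i\ve k$, is the coefficient
of $q^k$ in the term of \eqref{eq.Ind} indexed by $\ve m$.
\end{proposition}

\begin{proof}
The projections of the two contours to $\BC^N$ meet only at
$$
w^*=a+\tfrac12(1-i\ve)m,
$$
with intersection number $1$. Use this $w^*$ in Lemma \ref{lem.crit} to label the
points $p$ by $\kappa$. The intersection number of the contours is then a product
over $(j,n)$ of intersection numbers of plane curves.

Fix $j$ and drop it from the notation. Put $c=n-w^*$. The factor of index $n$ is
$\la\sigma,\sigma'_{\kappa_n}\ra$. Here $\sigma$ is the thimble of $f_c$ of direction
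$\ve\pi/4$ through $u^0_n(w^*)$, and $\sigma'_l$ is the thimble of direction
$-\ve\pi/4$ through $u^0_n(w^*)+2\pi il$. We claim that
\begin{equation}
\label{eq.gn}
\sum_{l\in\BZ}\la\sigma,\sigma'_l\ra\,x^{-\ve l}=
\begin{cases}
1-x+x^2-\cdots&\text{if } n>\max(0,m),\\
1+x^{-1}&\text{if } n<\min(0,m),\\
1&\text{otherwise.}
\end{cases}
\end{equation}

Complex conjugation reduces the claim to $\ve=1$. For $l=0$ the two curves meet
only at the critical point, with intersection number $1$. By \eqref{eq.sign},
$\Re(ce^{-i\pi/4})$ has the sign of $n$, and $\Re(ce^{i\pi/4})$ has the sign of
$n-m$. For $l\neq0$, the rays $f_c(\sigma)$ and $f_c(\sigma'_l)$ meet only if
$|\arg(-lc)|\le\pi/4$. This proves the third case. In the first two cases we may
deform $c$ to $1$ and to $-1$ respectively. The ends of the thimbles are then found
by rotating from direction $0$.

For $c=1$, take the critical point of $\sigma$ at $u=0$. The curve $\sigma$ comes
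from $-e^{i\pi/4}\infty$ and leaves to the right at height $\pi/4$. The curve
$\sigma'_0+2\pi il$ comes from $-e^{-i\pi/4}\infty$ and leaves to the right at height
$2\pi l-\pi/4$. So it starts above $\sigma$, and it ends below $\sigma$ exactly when
$l\le0$. As oriented curves, $\sigma'_l=(-1)^l(\sigma_0'+2\pi il)$. This gives the
first case.

For $c=-1$, take the critical point at $u=\pi i$. Both ends of $\sigma$ go to the
right, at heights $\pi/4$ and $2\pi+\pi/4$. Both ends of $\sigma'_0+2\pi il$ go to the
right, at heights $2\pi l-\pi/4$ and $2\pi(l+1)-\pi/4$. The ends interlace only for
$l=0$ and $l=1$, and the two intersection numbers have opposite signs. The factor
$(-1)^l$ gives the second case. This proves \eqref{eq.gn}.

Now substitute $x=q^{n-m/2}\lambda$ in \eqref{eq.gn} and multiply over
$n\in\calN$. Up to an order in $q$ which tends to infinity with $\ell$, the result
is
$$
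P_m(\lambda)=
\frac{(-q^{(1+|m|)/2}\lambda^{-1};q)_\infty}{(-q^{(1+|m|)/2}\lambda;q)_\infty}.
$$
On the other hand, put $x=-q^{1/2}\lambda$ in \eqref{eq.ID}. For $m>0$ the quotient
of the first $m$ factors of the numerator and of the denominator is
$\lambda^{-m}$. Thus, for all $m$,
\begin{equation}
\label{eq.Pm}
P_m(\lambda)=\sum_{e\in\BZ}(-q^{1/2})^eI_\Delta(m,e)\,\lambda^{e+m_+}.
\end{equation}

Restore the index $j$, and put $m'=\ve m$, $\kappa'=-\ve\kappa$ and $e=-Qm'$. For our
$w^*$ we have $\ve m^*_j=m'_{j,+}$. So \eqref{eq.kappa} and \eqref{eq.Vp} become
$$
\sum_n\kappa'_{jn}=e_j+m'_{j,+},\qquad
\frac{\ve V(p)}{2\pi i}=-r\cdot m'
+\sum_{j,n}\kappa'_{jn}\bigl(n-\tfrac{m_j}2\bigr).
$$
Recall that $P_m=P_{-m}$ and $2r\cdot m\in\BZ$. The required sum is therefore the
coefficient of $q^k$ in
$$
(-q^{1/2})^{-2r\cdot m'}\prod_j(-q^{1/2})^{e_j}I_\Delta(m'_j,e_j).
$$
Finally, $-2r\cdot m'+\mathbf 1\cdot e=-m'\cdot\bB^{-1}\nu$.
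\end{proof}

\begin{remark}
The coefficient of $\lambda^K$ in $P_m$ has order at least $|K|/2$ in $q$. By
\eqref{eq.Pm}, \eqref{eq.angles} and $0<a_j<\frac12$, the term of \eqref{eq.Ind}
indexed by $m$ has order at least
$\frac1{2\pi}\sum_j(\alpha_j'm_{j,+}+\alpha_j''m_{j,-})$. This confirms that
\eqref{eq.Ind} is a power series in $q^{1/2}$ with constant term $1$.
\end{remark}

\subsection{Proof of Theorem \ref{thm.1}}

\emph{Part} (a). Let $\gamma$ be a path from $0$ to $\zeta$ which stays in $\Omega$
after leaving $0$. The chain $T^{p_0}(\gamma)$ is bounded, so for large $\ell$ we have
$|\zeta-V|<\pi\ell$ on it. Define
$$
F(\zeta)=\int_{T^{p_0}(\gamma)}\widehat\Psi(w,\zeta-V)\,\omega .
$$
The integrand is a holomorphic form of top degree, and the boundary of the chain
lies in $V^{-1}(\zeta)$. Hence $F$ is an analytic continuation of $F_{p_0}$ along
$\gamma$. By Lemma \ref{lem.local}, $c_\ell^{-1}F^{(d)}$ continues $\hphi$.

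\medskip
\emph{Part} (b). Let $\iota=2\pi i\ve k$, and approach $\iota$ through the right
half-plane. For each $\ell$, choose disjoint Milnor balls around the geometric
critical points, permuted by $G$ and contained in $\{w\in U\}$. Then choose a disc
$\Delta$ around $\iota$ so small that the fibers over $\Delta$ are transverse to the
boundary spheres.

By Lemma \ref{lem.grad}(b), $|\nabla V|$ is bounded below over $\Delta$ outside the
balls. We may therefore modify the lifted vector fields, inside $\{w\in U\}$, so
that they are tangent to the spheres and have bounded speed outside the balls.
The estimate \eqref{eq.gronwall} is unaffected. These fields trivialize $V$ over
$\Delta$, outside the balls, on the region that our chains can reach. That region
has $|w|$ bounded independently of $\ell$.

So the Picard--Lefschetz theorem \cite{AGV} applies. A counterclockwise turn around
$\iota$ adds to $T^{p_0}(\gamma)$, modulo boundaries and chains in the fiber, a
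finite sum
$$
\sum_{V(p)=\iota}n_p\,T^p(\zeta-\iota),\qquad n_p\in\BZ .
$$
Only points over $m$ with $|m|\le m_0$ occur, where $m_0$ does not depend on $\ell$.
Enlarge $m_0$ so that the terms of \eqref{eq.Ind} with $|m|>m_0$ do not contribute
to $I_k$.

The function $F(\iota+\xi)-\frac1{2\pi i}\sum_pn_pF_p(\xi)\log\xi$ is single-valued
near $\xi=0$. It is also bounded, since in a Morse chart the chains can be chosen
with bounded volume as $\xi\to0$ in a sector. Hence it is holomorphic at $0$.
Differentiate $d$ times, and use Lemma \ref{lem.local} and $F_p(\xi)=O(\xi^d)$. This
gives
\begin{equation}
\label{eq.PL}
\hphi(\iota+\xi)=\frac1{2\pi i}\Bigl(\sum_pn_p\,\e(r\cdot m)\Bigr)
\hphi(\xi)\log\xi+\text{holomorphic}.
\end{equation}

It remains to compute $n_p$. Take two paths $\gamma_R,\gamma_L$ from $0$ which run
just to the right of the imaginary axis until they reach $\Delta$. Let them pass
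$\iota$ on the right and on the left respectively, and end at $\iota+i\ve\eta$, with
$\eta>0$ small. Modulo boundaries over $\Delta$ and chains in the last fiber,
$$
T^{p_0}(\gamma_R)-T^{p_0}(\gamma_L)=\ve\sum_pn_p\,T^p(i\ve\eta).
$$
Intersect both sides with $T^p_{-\ve\pi/2}$, which lies over the ray
$\iota+e^{-i\ve\pi/4}\BR_{\ge0}$. This ray misses $\gamma_L$. It meets the segment
from $\iota$ to $\iota+i\ve\eta$ only at $\iota$, and in the Morse chart at $p$ the
intersection number is $1$. Finally, $\gamma_R$ can be deformed through the right
half-plane into a long segment of $e^{i\ve\pi/4}\BR_{\ge0}$, without its endpoint
crossing the ray. Therefore
$$
\ve n_p=\bigl\la T^{p_0}_{\ve\pi/2},\,T^p_{-\ve\pi/2}\bigr\ra .
$$

We now replace the thimbles by contours. By \eqref{eq.proper} there is an $H$,
independent of $\ell$ and of the truncations, such that
$$
\ve\Im V>-H\ \text{ on } C^{p_0}_{\ve\pi/2}\cup T^{p_0}_{\ve\pi/2},\qquad
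\ve\Im V<H\ \text{ on } C^p_{-\ve\pi/2}\cup T^p_{-\ve\pi/2}.
$$
In particular the intersection numbers do not depend on the truncations once these
are long. Apply Proposition \ref{prop.compare} to the first argument. The chain
$E$ misses the second argument. Since $W$ is bounded, we can lengthen the second
argument until its boundary misses $W$. So $T^{p_0}_{\ve\pi/2}$ may be replaced by
$C^{p_0}_{\ve\pi/2}$. The same reasoning then applies to the second argument. For
large $\ell$, and all $p$ with $V(p)=\iota$ and $|m|\le m_0$, we obtain
$$
\ve n_p=\bigl\la C^{p_0}_{\ve\pi/2},\,C^p_{-\ve\pi/2}\bigr\ra .
$$
By Proposition \ref{prop.int}, the sum in \eqref{eq.PL} equals $\ve I_k$. This
proves \eqref{eq.main}.

\medskip
\emph{Part} (c). Let $\tau\to0$ with $\theta=\arg\tau$ in a compact subset of
$(-\pi,\pi)$. The contour of $\calI(\tau)$ may be moved to $a+ie^{i\theta/2}\BR^N$.
There the product in \eqref{eq.prod} is uniformly bounded, by Stirling's formula.
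By \eqref{eq.proper}, truncating the contour makes a relative error
$O(e^{-1/|\tau|})$.

Write the factors of \eqref{eq.prod} that correspond to $n\in\calN$ as integrals
over the thimbles of direction $\theta/2$. These are Euler's integral for $n>0$ and
Hankel's integral for $n<0$. Up to an exponentially small error,
$$
\calJ(\tau)=c_\ell^{-1}\tau^{-d}\int_{C^{p_0}_\theta}
\Psi^{\rm an}(w,\tau)\,e^{-V/\tau}\,\omega ,
$$
where the contour is truncated, and $\Psi^{\rm an}$ is $\e(r\cdot w)$ times the
remaining factors of the products. For bounded $w$ and large $\ell$, the function
$\Psi^{\rm an}$ is holomorphic and has $\Psi$ as its uniform Gevrey-1 asymptotic
expansion.

By Proposition \ref{prop.compare} we may replace the contour by $T^{p_0}_\theta$, and
then by the part of $T^{p_0}_\theta$ in the Morse chart. The errors are
exponentially small, and they remain so when $\arg\tau$ varies slightly. Laplace's
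method with an analytic Gevrey-1 amplitude now shows that $\vphi$ is the Gevrey-1
asymptotic expansion of $\calJ$ in every closed subsector of $|\arg\tau|<\pi$. By
Watson's theorem \cite{Ba}, a function with a Gevrey-1 expansion in a sector of
opening greater than $\pi$ is the Borel sum of that expansion in the bisecting
direction. This proves (c).
\qed

\section{An application: two-bridge links and other sharp triangulations}

Consider a sequence as in the definition of sharpness. The holonomies of all edges
and of the chosen slopes tend to $1$. It suffices to show that every subsequence
along which $z$ converges in $(\BC\cup\{\infty\})^N$ has limit $z^0$. We pass to such
a subsequence, and to further ones when needed. Recall that $D$ is continuous on
$\BC\cup\{\infty\}$ and vanishes on $\BR\cup\{\infty\}$.

\subsection{Proof of parts (a) and (b) of Theorem \ref{thm.2}}

If some shape tends to $0$, $1$ or $\infty$, the limit of $\sum D(z_j)$ is at most
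$(N-1)v_3$. Under the hypothesis of (a) this is excluded. So the limit is a solution
of the edge equations, and volume rigidity gives (a).

For (b), let $z_1,\dots,z_4$ be the limiting shapes at the diagonal of one
octahedron. If one of them is outside the open upper half-plane, then
$$
\sum D(z_j)\le3v_3<4D(i)=3.66\dots .
$$
Otherwise $z_1z_2z_3z_4=1$, so their arguments $\theta_j\in(0,\pi)$ add up to $2\pi$.
We have $D(z_j)\le D(e^{i\theta_j})$, with equality only for $|z_j|=1$, and
$D(e^{i\theta})$ is strictly concave on $(0,\pi)$. Hence $\sum D(z_j)\le4D(i)$, with
equality only if every $z_j$ equals $i$. As $4D(i)$ is the volume of the regular
ideal octahedron, (b) follows.
\qed

\subsection{Proof of part (c) of Theorem \ref{thm.2}}

We use the triangulation of \cite{SW} as described in Futer's appendix to
\cite{GF}. A word $W=W_1\cdots W_c$ in two letters determines a two-bridge link
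$K(W)$, which is hyperbolic exactly when both letters occur. The triangulation
contains triangulated four-punctured spheres $\Sigma_1,\dots,\Sigma_c$. The six
edges of each sphere form three opposite pairs. A layer $\Delta_i$ of two tetrahedra
flips one pair of $\Sigma_i$ and produces $\Sigma_{i+1}$. The sphere $\Sigma_1$ is
folded along the pair that a layer $\Delta_0$ would create, and $\Sigma_c$ is folded
along the pair that a layer $\Delta_c$ would flip.

Write $\Vol(W)$ for the volume of $K(W)$, and put $\Vol(W)=0$ if only one letter
occurs.

\begin{lemma}
\label{lem.super}
If $K(W)$ is hyperbolic and $W$ is the concatenation of $s\ge2$ nonempty words
$W^{(1)},\dots,W^{(s)}$, then $\sum_i\Vol(W^{(i)})<\Vol(W)$.
\end{lemma}

\begin{proof}
We recall the angle structures of \cite{GF}. Take
$\beta_0,\dots,\beta_c\in[0,\pi/2]$ with $\beta_0=\beta_c=\pi/2$. Give the
tetrahedra of $\Delta_i$ the angles
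\begin{align*}
&\pi-2\beta_i,\quad 2\beta_i-\beta_{i-1}-\beta_{i+1},\quad\beta_{i-1}+\beta_{i+1}
&&\text{if }W_i=W_{i+1},\\
&\pi-2\beta_i,\quad \beta_i+\beta_{i-1}-\beta_{i+1},\quad
\beta_i-\beta_{i-1}+\beta_{i+1}&&\text{if }W_i\ne W_{i+1}.
\end{align*}
On the polytope where all these angles are nonnegative, the total volume has a
unique maximum. It lies in the interior and gives the complete structure
\cite{GF}.

For each $W^{(i)}$ containing both letters, take its maximizing parameters. Put
$\beta=\pi/2$ at all other indices. At an index where $\beta=\pi/2$, the three angles
are nonnegative whatever the neighboring values are, and the volume is zero. We
have thus found a boundary point of the polytope of $W$ with volume
$\sum_i\Vol(W^{(i)})$.
\end{proof}

Now let $K(W)$ be hyperbolic. To an edge of $\Sigma_i$ attach a shear coordinate $X$:
minus the product of the shapes at that edge below $\Sigma_i$, or minus the inverse
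of the product above $\Sigma_i$. The first expression is unavailable only for the
four edges which the lower fold identifies, and the second only for the four which
the upper fold identifies. No edge is of both kinds, since both letters occur. When
both expressions are available, their ratio tends to $1$.

Up to factors tending to $1$, these coordinates have the following properties.
\begin{itemize}
\item The two edges along which a sphere is folded have $X=-1$.
\item The product of the three coordinates at a puncture is $1$, since it is the
holonomy of a meridian.
\item The tetrahedron that flips an edge with coordinate $X$ has shape $-1/X$
there. It gives the new edge the coordinate $1/X$, and multiplies the
coordinates of the four sides alternately by $1+X$ and $(1+X^{-1})^{-1}$.
\end{itemize}
The four puncture relations show that the ratio of the coordinates of two opposite
edges tends to a sign, which is the same for the three pairs. The fold makes this
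sign $+1$ on $\Sigma_1$, and each layer preserves it. So each $\Sigma_i$ carries a
triple $(X,X',X'')$ with $XX'X''\to1$.

Call $i$ \emph{singular} if the coordinate flipped by $\Delta_i$ tends to $-1$, and
call $0$ and $c$ singular too. A singular layer has limiting volume zero. A
nonsingular layer acts by
\begin{equation}
\label{eq.flip}
(X,X',X'')\mapsto\bigl(X^{-1},\,X'(1+X)^2,\,X''(1+X^{-1})^{-2}\bigr).
\end{equation}
It preserves multiplicative errors $1+o(1)$, because $X$ stays away from $-1$.

Let $i<i'$ be consecutive singular indices, and let $W'=W_{i+1}\cdots W_{i'}$. We
claim that the layers strictly between $\Delta_i$ and $\Delta_{i'}$ have limiting
volume at most $\Vol(W')$. Up to factors tending to $1$, the triple on
$\Sigma_{i+1}$ is $(-1,t,-1/t)$. So the shapes of these layers are, up to such
factors, fixed rational functions of $t$ with rational coefficients.

If $t\to0$ or $t\to\infty$, all limiting shapes lie in $\BR\cup\{\infty\}$, and the
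volume is zero. Otherwise all coordinates have limits in $\BC^\times$. These limits
form an exact orbit of \eqref{eq.flip} with $XX'X''=1$, and satisfy the folding
condition at both ends. The limiting shapes then solve the edge equations of the
triangulation of $K(W')$. Indeed, the equation at an edge formed from four edges by
a fold is $(X'X'')^2=1$.

If $W'$ contains both letters, the claim now follows from volume rigidity. If not,
number the flipped coordinates $X_0,\dots,X_{i'-i}$, the first and last being $-1$.
After inverting all of them if necessary, they satisfy
$$
X_{j-1}X_{j+1}=(1+X_j)^2 .
$$
Hence $X_j=-U_j(\xi)^2$, where $U_j$ is the Chebyshev polynomial of the second kind
and $X_1=-4\xi^2$. At the last index we get $U_{j-1}(\xi)U_{j+1}(\xi)=U_j(\xi)^2-1=0$.
So $\xi$ is real, all shapes are real, and the claim holds.

If there were a singular index other than $0$ and $c$, the claim and Lemma
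\ref{lem.super} would give $\lim\sum D(z_j)<\Vol(W)$. So there is none. For the same
reason, $t$ does not tend to $0$ or $\infty$. The limit is thus a solution of the edge
equations of $K(W)$, and volume rigidity shows that it is $z^0$.
\qed

\subsection{Proof of part (d) of Theorem \ref{thm.2}}

Here $W$ is a cyclic word containing both letters, the $\Sigma_i$ are punctured tori,
and each layer is one tetrahedron. The triangulation is geometric, and its angle
structures are given by the formulas above, with cyclic indices and no end
conditions \cite{GF}. The shear coordinates again obey \eqref{eq.flip}.

Up to edge holonomies, $(XX'X'')^2$ is the holonomy of the chosen slope. So the
logarithm of $XX'X''$ is a constant plus a rational combination of the left sides
of \eqref{eq.NZ}. It follows that $XX'X''$ tends to its value at the complete
structure. That value is $1$, because the three pleating angles add up to zero
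\cite{GF}.

Suppose that there is a singular index, and cut the cyclic word at all singular
indices. By the preceding argument, each piece $W'$ contributes at most
$\frac12\Vol(W')$. The proof of Lemma \ref{lem.super} exhibits the sum of these
numbers as the volume of a boundary point of the polytope of $W$. So the limiting
volume is less than $\Vol(M)$, a contradiction.

Hence no index is singular. The vector $(\log|X|,\log|X'|,\log|X''|)$ is then, up to
a bounded error, fixed by the composition of the piecewise linear versions of
\eqref{eq.flip}. This composition is the action of the monodromy on the space
$\BR^2/\{\pm1\}$ of measured laminations. It has no nonzero fixed point, since the
monodromy is Anosov. By rescaling, we see that the vector stays bounded. So no
shape degenerates, and volume rigidity concludes the proof.
\qed

\end{document}
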